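\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\QQ}{\mathcal{Q}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Integrable wave maps into three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $M$ be a Riemannian manifold. A map $u(x,y)$ into $M$, with derivatives $T=u_x$ and $Y=u_y$, is a \textbf{wave map} if
\begin{equation}\label{wave}
\nabla_yT=0 .
\end{equation}
This is the field equation of the two-dimensional sigma model with target $M$. It is integrable when $M$ is a symmetric space (Pohlmeyer \cite{Po}, Zakharov and Mikhailov \cite{ZM}, Eichenherr and Forger \cite{EF}), and it is an old problem to find the other targets for which it is integrable. In this paper, we solve the problem when $M$ has dimension three.

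We test integrability by symmetries, following Zhiber and Shabat \cite{ZS}. A \textbf{symmetry} of \eqref{wave} is a vector field $\xi$ along $u$ which depends analytically on $x$, $y$ and a finite jet of $u$, and which satisfies the Jacobi equation
\begin{equation}\label{jacobi}
\nabla_y\nabla_x\xi=R(Y,\xi)T
\end{equation}
as a consequence of \eqref{wave}. It need only be defined on an open set of jets.

Put $I=\frac12|T|^2$ and $\bar I=\frac12|Y|^2$. Every target has the \textbf{standard symmetries}
$$
f(x,I,I_x,\dots)\,T+\bar f(y,\bar I,\bar I_y,\dots)\,Y+Z(u),
$$
where $Z$ is a local homothetic vector field on $M$. A \textbf{higher symmetry} is one which is not standard on any open set.

The integrable metrics come from line geometry. Let $Q$ be a quadratic form on $\Lambda^2\R^4$, that is, the equation of a quadratic line complex. For nonzero $X\in\R^4$, the formula $v\mapsto Q(X\wedge v)$ defines a quadratic form on $\R^4/\R X$. Let $\Delta(X)$ be its determinant with respect to the volume form $\det(X,\cdot,\cdot,\cdot)$. This function is homogeneous of degree four, and is the equation of the Kummer surface of the complex. On the open set $M_Q$ of rays in $\R^4$ at which the form is positive definite, define the \textbf{Monge--Kummer metric}
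$$
g_Q=\frac{Q(X\wedge dX)}{\Delta(X)} .
$$

\begin{main}\label{A}
Let $M$ be a connected oriented real-analytic Riemannian three-manifold which is not locally the product of a surface and a line. The following are equivalent:
\begin{enumerate}
\item[\textup{(i)}] equation \eqref{wave} has a higher symmetry;
\item[\textup{(ii)}] near each point of $M$, there is a traceless symmetric tensor field $a$ such that, for all tangent vectors $T$ and $Y$,
\begin{equation}\label{star}
(\nabla_Ya)(T,T)=\Ric(T,Y\times T);
\end{equation}
\item[\textup{(iii)}] $M$ is locally isometric to a Monge--Kummer metric;
\item[\textup{(iv)}] near each point of $M$, equation \eqref{wave} has higher symmetries of every order greater than one.
\end{enumerate}
\end{main}

Products are excluded because their flat factor is a free field, which supplies higher symmetries whatever the surface may be. The theorem has the following global form.

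\begin{main}\label{B}
The closed simply connected real-analytic Riemannian three-manifolds for which \eqref{wave} has a higher symmetry are exactly the unit quaternions with the metrics
\begin{equation}\label{sphere}
g=\frac{\theta\cdot K\theta}{\det K},\qquad
\theta=X^{-1}dX,\qquad K=P+\Ad_X^{-1}P'\Ad_X ,
\end{equation}
where $P$ and $P'$ are positive diagonal $3\times3$ matrices. This family has five essential parameters, and its general member has no Killing field.
\end{main}

Several members of the family are well known. If $P'$ is scalar, we obtain the anisotropic chiral field of Cherednik \cite{C}. The case where $P$ and $P'$ both have a repeated eigenvalue contains the sausage of Fateev \cite{F}, whose Lax pair was found by Lukyanov \cite{L}.

Earlier searches for integrable three-dimensional targets start from an ansatz with isometries. Balog, Forg\'acs, Horv\'ath and Palla \cite{BFHP} assume $SU(2)$ symmetry. Lukyanov assumes two commuting Killing fields, and remarks that without such an assumption a classification of zero-curvature representations seems hopeless, even in low dimensions. Both papers allow a Wess--Zumino term, which we do not consider. Mohammedi \cite{M} has written down general equations for a Lax pair, and special classes of two-dimensional targets are studied by Clelland and Vassiliou \cite{CV} and by Bykov and L\"ust \cite{BL}. Theorem~\ref{A} assumes no isometries, no form for a Lax pair, and no bound on the order of the symmetry.

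We give an explicit Lax pair for every $g_Q$, with spectral parameter on a curve of arithmetic genus two. Costello and Yamazaki \cite{CY} have constructed integrable sigma models on moduli spaces of bundles over curves of any genus. We expect that for general $Q$ ours is a real form of their rank two, genus two model, but we neither prove nor use this.

In Sections 1 and 2, we show that (i) implies (ii). In Section 3, we solve \eqref{star}, proving that (ii) and (iii) are equivalent. Section 4 contains the Lax pair and the proof that (iii) implies (iv); since (iv) implies (i), this completes the proof of Theorem~\ref{A}. In Section 5, we prove Theorem~\ref{B} and compute the Ricci flow of these metrics.

We use the convention $R(Y,Z)=[\nabla_Y,\nabla_Z]-\nabla_{[Y,Z]}$, identify symmetric tensors with self-adjoint endomorphisms, and write $\hat v$ for the endomorphism $w\mapsto v\times w$. If $G$ is the Einstein tensor, then in dimension three
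$$
R(Y,Z)w=G(Y\times Z)\times w .
$$
All functions on jet spaces are analytic, and we shrink their domains when necessary.

\numberwithin{equation}{section}

\section{The jet space of the wave map equation}

The jet space of \eqref{wave} has coordinates $x$, $y$, $u$, and the vectors $T_j=\nabla_x^jT$ and $Y_j=\nabla_y^jY$, $j\ge0$. We work where $T$ and $Y$ are nonzero. Pull this space back to the bundle $\FF$ of oriented orthonormal frames $p$ of $M$, so that $T_j$ and $Y_j$ become elements of $V=\R^3$. Let $\p_j$ be the derivative with respect to $T_j$.

Let $D_y$ be the total derivative, lifted so as to move the frame by parallel transport. On the components of a tensor, it acts as $\nabla_y$. Introduce the endomorphisms
$$
\Omega=R(Y,T),\qquad S=R(Y,\cdot)T .
$$
We have $D_yY_j=Y_{j+1}$ and $D_yT=0$. Since $[\nabla_y,\nabla_x]=\Omega$, induction gives
$$
D_yT_j=\sum_{i=0}^{j-1}\binom{j}{i+1}(\nabla_x^i\Omega)\,T_{j-1-i}.
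$$
As $\nabla_xY=0$, this is linear in $Y$, with coefficients depending on $p$ and $T_0,\dots,T_{j-1}$. The terms with $i=0$ and $i=j-1$ show that
\begin{equation}\label{top}
\p_{j-1}(D_yT_j)=j\Omega+S,\qquad j\ge2 .
\end{equation}

\begin{lemma}\label{noY}
Suppose that $D_yF$ is a linear form in $Y$ whose coefficients depend only on $x$, $p$ and the $T_j$. Then $F$ is independent of $y$ and of all the $Y_j$.
\end{lemma}
\begin{proof}
If $Y_j$ were the last of these vectors on which $F$ depends, then $D_yF$ would depend on $Y_{j+1}$. Thus $F$ involves no $Y_j$, and $\p F/\p y$ is the part of $D_yF$ of degree zero in $Y$.
\end{proof}

For $j\ge1$, let $t_j$ be the projection of $T_j$ to $T^\perp$, and let $I_j$ be the $j$th total $x$-derivative of $I$. Since $I_j-T\cdot T_j$ depends only on $T_1,\dots,T_{j-1}$, we may use $(t_j,I_j)$ as coordinates in place of $T_j$. Let $d_j$ be the derivative with respect to $t_j$ in these coordinates.

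The functions $x,T,I_1,I_2,\dots$ are annihilated by $D_y$, and we call them the \textbf{parameters}. Once they are fixed, $D_y$ induces vector fields $D_Y$, $Y\in V$, on each of the manifolds
$$
J^j=\FF\times(T^\perp)^j=\{(p,t_1,\dots,t_j)\}.
$$
The coefficients of these vector fields on $J^j$ do not involve $t_j$, so they commute with $d_j$.

\section{Symmetries and holonomy}

In this section, we assume that $M$ is as in Theorem~\ref{A}, and that (ii) fails. We will show that there are no higher symmetries.

Let $W\subset\End V$ be the space of traceless symmetric matrices. For $Y\in V$, let $H_Y$ be the vector field on $\FF\times\End V$ whose first component is the horizontal vector field determined by $Y$, and whose second component is $G\hat Y$. The projection of $G\hat Y$ to $W$ is $\frac12[\Ric,\hat Y]$, and \eqref{star} may be written
\begin{equation}\label{star2}
\nabla_Ya=\tfrac12[\Ric,\hat Y].
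\end{equation}

\begin{lemma}\label{hol}
At each point of $\FF\times\End V$, the values of the Lie algebra generated by the $H_Y$ form a subspace which projects onto the tangent space of $\FF$ and contains $0\oplus W$.
\end{lemma}
\begin{proof}
The $H_Y$ span the horizontal distribution of an analytic connection on a principal bundle with group $SO(3)\ltimes\End V$. Its parallel transport is given by the affine equation $\nabla_Y\Psi=G\hat Y$. By Nagano's theorem \cite{N}, the Lie algebra generated by a family of analytic vector fields spans the tangent spaces of its orbits. Here the orbits are the holonomy bundles.

The holonomy algebra $\mathfrak g$ projects onto $\mathfrak{so}(3)$, since a proper subalgebra of $\mathfrak{so}(3)$ fixes a vector and $M$ is not locally a product. Hence $\mathfrak g\cap\End V$ is a submodule of $\End V\cong\R\oplus V\oplus W$. Suppose that it does not contain $W$. Its projection to $W$ then vanishes, so the image of $\mathfrak g$ in $\mathfrak{so}(3)\ltimes W$ is the graph of a cocycle. Since $H^1(\mathfrak{so}(3),W)=0$, this image fixes a point of the affine space $W$. Parallel transport of that point solves \eqref{star2} on every simply connected open set, contrary to our assumption.
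\end{proof}

In the next two lemmas, the parameters are fixed.

\begin{lemma}\label{obs}
The Lie algebra generated by the $D_Y$ spans every tangent space of $J^1$. If $F$ is a local function on $J^1$, and $D_YF=\ell(G\hat Y)$ for a constant linear form $\ell$ on $\End V$, then $\ell(A)=0$ for each $A\in W$ having $T$ as an eigenvector.
\end{lemma}
\begin{proof}
We have $D_Yt_1=(G\hat YT)\times T$. Thus, for any $t\in T^\perp$, the map
$$
(p,\Psi)\longmapsto(p,\,t+\Psi T\times T)
$$
carries $H_Y$ to $D_Y$. The vectors $AT\times T$, $A\in W$, fill $T^\perp$, so the first assertion follows from Lemma~\ref{hol}. The function $F(p,t+\Psi T\times T)-\ell(\Psi)$ is annihilated by the $H_Y$, and hence by $0\oplus W$. It follows that $\ell(A)=d_1F(AT\times T)$.
\end{proof}

Both $\Omega$ and $S$ are linear functions of $G\hat Y$. Replacing $G\hat Y$ by $A$ has the effect
\begin{equation}\label{subst}
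\Omega\longmapsto\widehat{AT},\qquad S\longmapsto-\hat TA .
\end{equation}
Let $W_T=\{A\in W: AT=0\}$. The map $A\mapsto-\hat TA$ is a bijection of $W_T$, and each nonzero element of $W_T$ is invertible on $T^\perp$.

\begin{lemma}\label{descent}
For each $j\ge2$, the following hold:
\begin{enumerate}
\item[\textup{(a$_j$)}] the Lie algebra generated by the $D_Y$ spans the tangent spaces of $J^j$ on a dense open set;
\item[\textup{(b$_j$)}] if $F$ is a local function on $J^j$, and each $D_YF$ is independent of $t_j$ and $t_{j-1}$, then $F$ is independent of $t_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $j$; Lemma~\ref{obs} supplies (a$_1$).

We first claim that if $\alpha$ is a constant linear form on $T^\perp$, $\psi$ is a local function on $J^{j-1}$, and each $D_Y(\alpha(t_j)+\psi)$ is independent of $t_{j-1}$, then $\alpha=0$. Indeed, applying $d_{j-1}$ and using \eqref{top}, we obtain
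$$
D_Y(d_{j-1}\psi)=-\alpha\circ(j\Omega+S)|_{T^\perp},
$$
where $\alpha$ is extended by $\alpha(T)=0$. The right-hand side is a function on $\FF$. By (b$_{j-1}$), \dots, (b$_2$), the components of $d_{j-1}\psi$ are functions on $J^1$. Lemma~\ref{obs} and \eqref{subst} now give $\alpha\circ\hat TA=0$ for all $A\in W_T$, which proves the claim.

Let $\mathcal E$ be the distribution on $J^j$ spanned by the Lie algebra in (a$_j$). Work near a point where it has maximal rank and projects onto the tangent space of $J^{j-1}$. It is integrable, and invariant under translations of $t_j$. The kernel of the projection is a subspace $U\subset T^\perp$. The flows of the $D_Y$ preserve $\mathcal E$ and commute with translations, so $U$ is constant, by (a$_{j-1}$).

If $U\ne T^\perp$, choose $\alpha\ne0$ vanishing on $U$. The distribution $\mathcal E+\ker\alpha$ is integrable, invariant under translations, and of corank one. Its leaves are therefore the level sets of a function $\alpha(t_j)+\psi$. This contradicts the claim, and proves (a$_j$).

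If $F$ is as in (b$_j$), then $D_Y(d_jF)=0$. By (a$_j$), $d_jF$ is a constant $\alpha$. Thus $F=\alpha(t_j)+\psi$, and the claim shows that $\alpha=0$.
\end{proof}

In particular, Lemmas \ref{noY} and \ref{descent} show that a function annihilated by $D_y$ depends only on the parameters.

\begin{theorem}
If \textup{(ii)} fails, every symmetry is standard on some open set.
\end{theorem}
\begin{proof}
Let $\xi$ be a symmetry, and put $\phi=\nabla_x\xi$, so that $D_y\phi=S\xi$. Suppose that $T_m$ is the last of the $T_j$ on which $\xi$ depends, with $m\ge1$, and put $\Phi=\p_m\xi=\p_{m+1}\phi$. Applying $\p_{m+1}$ and $\p_m$ to the equation, and using \eqref{top}, we find
$$
D_y\Phi=0,\qquad D_y(\p_m\phi)=[S,\Phi]-(m+1)\Phi\Omega .
$$
Thus $\Phi$ depends only on the parameters. By Lemmas \ref{noY} and \ref{descent}, the components of $\p_m\phi$ are functions on $J^1$ once the parameters are fixed. Lemma~\ref{obs} gives
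\begin{equation}\label{Phi}
[\Phi,\hat TA]=(m+1)\,\Phi\,\widehat{AT}
\end{equation}
for every $A\in W$ having $T$ as an eigenvector.

Taking $A\in W_T$, we see that $\Phi$ commutes with $W_T$. It therefore preserves $\R T$ and $T^\perp$, and acts on $T^\perp$ as a scalar $c$. Next, let $A$ equal $2$ on $\R T$ and $-1$ on $T^\perp$. Then \eqref{Phi} reads $0=2(m+1)c\hat T$, so $c=0$. Hence $\Phi=c'\,TT^t$, and rotation invariance shows that $c'$ is a function of $x,I,I_1,\dots,I_m$. Choose $f$ with $\p f/\p I_m=c'$. The symmetry $\xi-fT$ does not depend on $T_m$.

Repeating this step, and the same step with $x$ and $y$ exchanged, we may suppose that $\xi$ depends only on $x,y,p,T,Y$. The matrix $\Phi=\p_0\xi=\p_1\phi$ is again annihilated by $D_y$, so it is an equivariant function of $x$ and $T$:
$$
\Phi=c+c'\,TT^t+c''\,\hat T ,
$$
with coefficients depending on $x$ and $I$. Symmetry of the second derivative $\p_0^2\xi$ on two vectors of $T^\perp$ gives $c''=0$. On $T$ and a vector of $T^\perp$, it gives $c'=\p c/\p I$. Thus $\Phi=\p_0(cT)$. Subtracting $cT$, and the corresponding multiple of $Y$, leaves a symmetry $Z(x,y,u)$.

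By \eqref{jacobi}, the function
$$
T\cdot\nabla_xZ=T\cdot\frac{\p Z}{\p x}+T\cdot\nabla_TZ
$$
is annihilated by $D_y$. It is rotation invariant, so it depends only on $x$ and $I$. Hence $\p Z/\p x=0$, and $T\cdot\nabla_TZ$ is a constant multiple of $|T|^2$. In the same way $\p Z/\p y=0$, so $Z$ is a homothetic vector field.
\end{proof}

\section{Quadratic line complexes}

Let $\langle\ ,\ \rangle$ be the \textbf{Pl\"ucker form} on $\Lambda^2\R^4$, given by the wedge product, and write $Q(\omega)=\langle\QQ\omega,\omega\rangle$ with $\QQ$ self-adjoint. Adding a scalar to $\QQ$ does not change $g_Q$, so we normalize $\tr\QQ=0$. Represent each ray of $M_Q$ by its point $X$ with $\Delta(X)=1$. The tangent space is then $\R^4/\R X$, and the volume form is $\det(X,\cdot,\cdot,\cdot)$. We have $g_Q=\langle\QQ(X\wedge dX),X\wedge dX\rangle$, and we define
$$
a=\langle\QQ^2(X\wedge dX),X\wedge dX\rangle .
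$$
These constructions commute with the action of $SL(4,\R)$.

Given a unimodular basis $e_0,\dots,e_3$, write $(p,q)\in\R^3\oplus\R^3$ for the bivector
$$
e_0\wedge p+q_1\,e_2\wedge e_3+q_2\,e_3\wedge e_1+q_3\,e_1\wedge e_2 .
$$
Then $\langle(p,q),(p',q')\rangle=p\cdot q'+q\cdot p'$, and $(e_0+z)\wedge v=(v,z\times v)$ for $z,v\in\R^3$.

\begin{lemma}\label{normal}
Each oriented orthonormal frame at $X\in M_Q$ lifts to a unique unimodular basis, with $e_0=X$, in which
\begin{equation}\label{nf}
Q(p,q)=|p|^2+2\,p\cdot Bq+q\cdot Eq ,
\end{equation}
with $B$ and $E$ symmetric and $\tr B=0$.
\end{lemma}
\begin{proof}
Any lift is unimodular and gives \eqref{nf}, with $E$ symmetric and $2\tr B=\tr\QQ=0$. Replacing $e_i$ by $e_i+b_ie_0$ replaces $B$ by $B-\hat b$. Exactly one choice of $b$ makes $B$ symmetric.
\end{proof}

We call this the \textbf{normal form} at $X$, and use $z$ as a coordinate near $X$. We will often use the identity
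\begin{equation}\label{cross}
B(v\times w)+Bv\times w+v\times Bw=0 ,
\end{equation}
which holds for every traceless symmetric matrix $B$.

\begin{proposition}\label{compute}
The metric $g_Q$ and the tensor $a$ satisfy \eqref{star}. At the origin of a normal form,
\begin{equation}\label{aRic}
a=2B,\qquad \Ric=2E+6B^2-4\tr B^2 .
\end{equation}
\end{proposition}
\begin{proof}
By Lemma~\ref{normal}, it suffices to calculate at $z=0$. We have $g_Q=h/\Delta$ with $\Delta=\det h$, where
$$
h=1+[B,\hat z]-\hat zE\hat z
$$
is the classical Monge metric of the complex (see \cite{FPV}). The function $h(v,v)=Q(v,z\times v)$ is constant in the direction $v$, so $\p_kh_{ij}+\p_ih_{jk}+\p_jh_{ki}=0$, where now $\p_k=\p/\p z_k$. The Christoffel symbols of $h$ are therefore $\Gamma^k_{ij}=-h^{kl}\p_lh_{ij}$.

At the origin, $d\Delta=0$ and $\sum_k\p_kh_{kl}=0$. In particular, $g_Q$ and $h$ have the same Christoffel symbols there:
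\begin{equation}\label{Gamma}
\Gamma(Y,T)=-T\times BY-Y\times BT=-(2\hat TB+B\hat T)Y .
\end{equation}
The Ricci tensor of $h$ at the origin is
$$
\p_k\Gamma^k_{ij}-\tfrac12\p_i\p_j\log\Delta-\Gamma^k_{il}\Gamma^l_{jk}.
$$
Let $\Box=\sum_k\p_k^2$. The conformal factor $\Delta^{-1}$ adds $\frac12\p_i\p_j\log\Delta+\frac12\delta_{ij}\Box\log\Delta$. For a unit vector $T$, it follows that
$$
\Ric(T,T)=-\Box h(T,T)-\tr(2\hat TB+B\hat T)^2+\tfrac12\Box\log\Delta .
$$

The first term equals $2\,T\cdot ET-2\tr E$. For the second, we have $\tr(B^2\hat T^2)=|BT|^2-\tr B^2$. Squaring $B\hat T+\hat TB=-\widehat{BT}$ then gives $\tr(B\hat T)^2=\tr B^2-2|BT|^2$, so
$$
\tr(2\hat TB+B\hat T)^2=5\tr(B\hat T)^2+4\tr(B^2\hat T^2)=\tr B^2-6|BT|^2 .
$$
Finally,
$$
\log\Delta=-\tr(\hat zE\hat z)-\tfrac12\tr[B,\hat z]^2+O(|z|^3),
$$
whose Laplacian is $4\tr E-6\tr B^2$. Adding the three terms gives the formula for $\Ric$.

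Since $\QQ(p,q)=(Bp+Eq,\,p+Bq)$, we have
\begin{align*}
a(T,T)&=2\Delta^{-1}\bigl(BT+E(z\times T)\bigr)\cdot\bigl(T+B(z\times T)\bigr)\\
&=2\,T\cdot BT+2\,T\cdot(E+B^2)(z\times T)+O(|z|^2).
\end{align*}
Thus $a=2B$ at the origin. By \eqref{Gamma} and \eqref{cross},
\begin{align*}
(\nabla_Ya)(T,T)&=2\,T\cdot(E+B^2)(Y\times T)+4\,BT\cdot(T\times BY)\\
&=T\cdot(2E+6B^2)(Y\times T),
\end{align*}
which is \eqref{star}.
\end{proof}

\begin{proposition}\label{unique}
An analytic solution $(g,a)$ of \eqref{star}, with $a$ traceless, is determined near a point, up to isometry, by the components of $a$ and $\Ric$ in an oriented orthonormal frame at that point.
\end{proposition}
\begin{proof}
Let $e_1,e_2,e_3$ be the frame, and let $C_i\in W$ be the derivative of the traceless Ricci tensor in the direction $e_i$. Applying the Ricci identity to \eqref{star2}, we obtain
$$
[C_i,\hat e_j]-[C_j,\hat e_i]=2\,[R(e_i,e_j),a].
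$$
Identify $\Lambda^2V$ with $V$. The left-hand side is then the image of $C\in V\otimes W$ under $\sum_j\hat e_j\otimes\ad\hat e_j$. The module $V\otimes W$ is the sum of the irreducible modules of spins $l=1,2,3$. Comparing Casimir operators, we see that this operator acts on them by $\frac12(8-l(l+1))$, that is, by $3$, $1$ and $-2$. It is therefore invertible, and $C$ is a universal polynomial in $a$ and $\Ric$.

The contracted Bianchi identity expresses the derivative of the scalar curvature in terms of $C$. Thus $\nabla a$ and $\nabla\Ric$ are universal polynomials in $a$ and $\Ric$. By induction, so are all covariant derivatives of $a$ and of the curvature. The germ of an analytic metric is determined by its curvature and the covariant derivatives of the curvature at one point \cite[Chapter VI, \S7]{KN}.
\end{proof}

Proposition~\ref{compute} shows that (iii) implies (ii). Conversely, \eqref{aRic} can be solved uniquely for $B$ and $E$, whatever the values of $a$ and $\Ric$. By Proposition~\ref{unique}, every solution of \eqref{star} is locally isometric to the resulting metric $g_Q$. Hence (ii) implies (iii).

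\section{The Lax pair and the Lenard recursion}

Let $M=M_Q$, and consider the pencil of forms $Q_\lambda=Q+\lambda\langle\ ,\ \rangle$. The planes $\mathcal A_X=X\wedge\R^4$ form a subbundle $\mathcal A$ of the trivial bundle with fibre $\Lambda^2\R^4$. The map $v\mapsto X\wedge v$ identifies $TM$ with $\mathcal A$, and each $Q_\lambda$ restricts to $g_Q$.

Let $\mathcal N$ be the orthogonal complement of $\mathcal A$ with respect to $Q_\lambda$. Since $\mathcal A$ is maximal isotropic for the Pl\"ucker form, we may also identify $\mathcal N$ with $TM$: the bivector $\omega$ corresponds to $w$ if $\langle\omega,X\wedge v\rangle=g_Q(w,v)$ for all $v$. Let $N$ be the symmetric tensor on $M$ corresponding to $-Q_\lambda|_{\mathcal N}$. Projection of the trivial connection to $\mathcal N$ gives a connection $\nabla'$ on $TM$ which preserves the bilinear form $N$. Denote its curvature by $R'$.

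\begin{lemma}\label{pencil}
We have $N=\lambda^2+\lambda a+b$, with $b$ independent of $\lambda$, and $\det N=\det(\QQ+\lambda)$. Furthermore,
$$
\nabla'_Yw=\nabla_Yw+(a-\lambda)(Y\times w),\qquad
R'(Y,T)w=(Y\times T)\times Nw .
$$
\end{lemma}
\begin{proof}
Work at the origin of a normal form. The vector $w$ corresponds to $(-(B+\lambda)w,\,w)\in\mathcal N$. Hence $N=(B+\lambda)^2-E$, which gives the first two assertions.

Near the origin, a section $(p,q)$ of $\mathcal N$ corresponds to the vector field $w$ for which $q-z\times p=\Delta^{-1/2}hw$. At the origin, therefore,
$$
\nabla'_Yw=\p_Yq=\nabla_Yw-\Gamma(Y,w)+[B,\hat Y]w-Y\times(B+\lambda)w .
$$
By \eqref{Gamma} and \eqref{cross}, this equals $\nabla_Yw+(2B-\lambda)(Y\times w)$.

Differentiating $(v,z\times v)$, we see that the second fundamental form of $\mathcal A$ is $\sigma_Yv=Y\times v$. That of $\mathcal N$ is minus its adjoint with respect to $Q_\lambda$, namely $\sigma'_Yw=-Y\times Nw$. The Gauss equation $R'(Y,T)=\sigma_T\sigma'_Y-\sigma_Y\sigma'_T$ gives the last formula.
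\end{proof}

The \textbf{spectral curve} is the curve
$$
\nu^2=\det(\QQ+\lambda).
$$
For a point of this curve with $\nu\ne0$, put $v*w=\nu N^{-1}(v\times w)$. This is the cross product of the metric $N$, so it is parallel for $\nabla'$. The operators $v*$ are skew with respect to $N$, and
\begin{equation}\label{comm}
[Y*,T*]\,w=N(Y,w)\,T-N(T,w)\,Y=R'(Y,T)w .
\end{equation}
Along any map $u(x,y)$, define the \textbf{Lax operators}
\begin{align*}
L_x&=\nabla'_x+T{*}=\nabla_x+(a-\lambda+\nu N^{-1})\hat T,\\
L_y&=\nabla'_y-Y{*}=\nabla_y+(a-\lambda-\nu N^{-1})\hat Y .
\end{align*}
They preserve $N$ and $*$.

\begin{theorem}\label{lax}
We have $[L_y,L_x]=2(\nabla_yT)*$. In particular, the Lax operators commute if and only if $u$ is a wave map. In that case, $Nw$ satisfies \eqref{jacobi} whenever $L_xw=L_yw=0$.
\end{theorem}
\begin{proof}
We have
$$
[L_y,L_x]=R'(Y,T)-[Y*,T*]+(\nabla'_yT+\nabla'_xY){*} .
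$$
The first two terms cancel by \eqref{comm}. By Lemma~\ref{pencil}, $\nabla'_yT+\nabla'_xY=2\nabla_yT$.

Now vary a wave map by a compactly supported vector field $\eta$, identifying the pulled-back tangent bundles by parallel transport for $\nabla'$. The variations of $L_x$ and $L_y$ are skew for $N$, so they have the form $\theta_1*$ and $\theta_2*$, with $\theta_1$ and $\theta_2$ compactly supported. The variation of the identity just proved is
$$
L_y\theta_1-L_x\theta_2=2\mathcal J\eta,\qquad
\mathcal J\eta=\nabla_y\nabla_x\eta-R(Y,\eta)T .
$$
Pairing with $w$ gives $2\,Nw\cdot\mathcal J\eta=\p_yN(w,\theta_1)-\p_xN(w,\theta_2)$, whose integral vanishes. The Jacobi operator $\mathcal J$ is formally self-adjoint and $\eta$ is arbitrary, so $\mathcal J(Nw)=0$.
\end{proof}

To obtain symmetries, we construct $w$ as a formal series, in the manner of Gelfand and Dikii \cite{GD}. Expand at $\lambda=\infty$ on the branch $\nu=-\lambda^3+O(\lambda)$. Then $\nu N^{-1}=-\lambda+a+O(\lambda^{-1})$, so
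$$
L_x=\nabla_x-2\lambda\hat T+O(1),\qquad L_y=\nabla_y+O(\lambda^{-1}).
$$
The proof of Theorem~\ref{lax} applies, coefficient by coefficient, to series in $\lambda^{-1}$. Put $\tau=T/|T|$.

\begin{proposition}
There is a series $w=\sum_{k\ge0}w_k\lambda^{-k}$, with $w_0=\tau$ and $w_k$ a function of $u,T_0,\dots,T_k$, such that $L_xw=L_yw=0$ on the jet space of \eqref{wave}. For each $k\ge1$,
$$
\xi_k=w_k+aw_{k-1}+bw_{k-2}\qquad(w_{-1}=0)
$$
is a higher symmetry of order $k+1$.
\end{proposition}
\begin{proof}
The coefficient of $\lambda^{1-k}$ in $L_xw$ is $-2\,T\times w_k+\nabla_xw_{k-1}$, plus terms involving $w_0,\dots,w_{k-1}$ without derivatives. Choose the component of $w_k$ in $T^\perp$ so that this coefficient is parallel to $T$. Choose its component along $T$ so that $\lambda^{-2}N(w,w)=1$ to order $\lambda^{-k}$. This \textbf{Lenard recursion} defines $w$. We have $L_xw=f\tau$ for a scalar series $f$, and $N(w,L_xw)=0$ forces $f=0$.

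Put $w'=L_yw$. Since the Lax operators commute, $L_xw'=0$; also, $N(w,w')=0$. If $w'$ were nonzero, its leading coefficient would be parallel to $T$ by the first equation, and orthogonal to $T$ by the second. Hence $w'=0$.

Each $\xi_k$ is a coefficient of $Nw$, and every finite jet is attained by a local wave map, so $\xi_k$ is a symmetry by Theorem~\ref{lax}. The recursion shows that, on $T^\perp$,
$$
d_k\xi_k=d_kw_k=|T|^{-1}(2\hat T)^{-k}\ne0 .
$$
Standard symmetries are annihilated by $d_k$, so $\xi_k$ is a higher symmetry.
\end{proof}

This completes the proof of Theorem~\ref{A}. The first of these symmetries is
$$
-2\xi_1=|T|^{-1}\tau\times\nabla_x\tau-2a\tau+a(\tau,\tau)\tau ,
$$
which is the vortex filament flow of $M$, corrected by the tensor $a$.

\section{The three-sphere and the Ricci flow}

\begin{lemma}\label{rigid}
Let $U$ be a connected open subset of $M_Q$ which is not locally a product. Every orientation-preserving local isometry $U\to M_{Q'}$ is induced by an element of $SL(4,\R)$ carrying $Q$ to $Q'$.
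\end{lemma}
\begin{proof}
Two traceless solutions of \eqref{star} on $U$ differ by a parallel tensor, which vanishes because the holonomy algebra is $\mathfrak{so}(3)$. Thus the isometry preserves $a$ as well as $\Ric$. By \eqref{aRic}, the normal forms of $Q$ and $Q'$ at corresponding frames coincide. The linear map matching the two bases of Lemma~\ref{normal} induces an isometry with the same value and differential at one point, and hence the same isometry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $M$ be closed and simply connected, with a higher symmetry. By de Rham's decomposition theorem, $M$ is not locally a product. Theorem~\ref{A} and Lemma~\ref{rigid} allow us to continue a Monge--Kummer chart along every path, and so give a local isometry $M\to M_Q$. Its image is open and compact in the sphere of rays. Thus $M_Q$ is the whole sphere, and the map, being a covering, is an isometry.

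It follows that $Q$ is positive on all nonzero decomposable bivectors, which are the null vectors of the Pl\"ucker form. Finsler's lemma \cite{Fi} states that if one real quadratic form is positive on the nonzero null vectors of another, it becomes positive definite on adding a suitable multiple of the other. Hence some $Q_\lambda$ is positive definite, and can be diagonalized together with the Pl\"ucker form. Since $SL(4,\R)$ maps onto the identity component of $O(3,3)$, this can be done by a unimodular change of basis of $\R^4$.

Identify $\R^4$ with the quaternions. The self-dual and anti-self-dual parts of $X\wedge dX$ are, up to order and a constant factor, $\operatorname{Im}(\bar X\,dX)$ and $\operatorname{Im}(dX\,\bar X)$. On the unit sphere these are $\theta$ and $\Ad_X\theta$. Thus $Q(X\wedge dX)=\theta\cdot K\theta$ and $\Delta=\det K$, which is \eqref{sphere}. Conversely, each metric \eqref{sphere} is a Monge--Kummer metric, so Theorem~\ref{A} applies to it.

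Up to a fixed factor and a common shift, the eigenvalues of $\QQ$ are those of $P$ and $-P'$. They sum to zero, and by Lemma~\ref{rigid} they are invariants of the oriented metric. This gives five essential parameters. When they are distinct, the stabilizer of $\QQ$ in $SL(4,\R)$ is finite, so there are no Killing fields, even locally.
\end{proof}

Integrable sigma models are expected to form finite-dimensional families preserved by the Ricci flow; see \cite{L} and Hoare, Levine and Tseytlin \cite{HLT}. For the metrics of Theorem~\ref{A}, the flow is a cubic equation for a single matrix.

\begin{proposition}
If
$$
\frac{d\QQ}{dt}=-4\QQ^3+(\tr\QQ^2)\,\QQ+\tfrac23\tr\QQ^3 ,
$$
then the metrics $g_Q$ on the sphere of rays satisfy $\p g_Q/\p t=-2\Ric$ wherever they are defined.
\end{proposition}
\begin{proof}
The last term preserves $\tr\QQ=0$ and does not affect the metric. At the origin of a normal form, $\tr\QQ^2=2\tr B^2+2\tr E$, and the form $\langle\QQ^3\omega,\omega\rangle$ restricts to $E+3B^2$ on $\mathcal A$. The numerator of $g_Q$ therefore has derivative
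$$
k=-4E-12B^2+2\tr B^2+2\tr E ,
$$
and the denominator has derivative $\tr k=2\tr E-6\tr B^2$. Thus
$$
\p g_Q/\p t=k-\tr k=-4E-12B^2+8\tr B^2,
$$
which equals $-2\Ric$ by \eqref{aRic}.
\end{proof}

\end{document}
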